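\documentclass{amsart}
\usepackage{amssymb,a4wide}
\usepackage{amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\eps}{\varepsilon}
\newcommand{\dev}{\mathrm{dev}}
\newcommand{\GL}{\mathrm{GL}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem*{con}{Convention}

\theoremstyle{remark}
\newtheorem{rem}{Remark}

\title{A closed affine manifold with a non-constant polynomial function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fried showed that on a closed affine manifold of dimension at most three, a function which is polynomial in the affine charts must be constant. Whether any closed affine manifold carries a non-constant polynomial function was stated as an open problem by Goldman and Hirsch in 1982. We construct such a manifold. It is aspherical and has polycyclic fundamental group. We also obtain a closed pseudo-Riemannian manifold with a non-constant function whose covariant derivatives of high order vanish.
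\end{abstract}

\maketitle

\section{Introduction}

\subsection{Polynomial functions and main result}
Let $M$ be a connected affine manifold of dimension $m$, that is, a manifold with a flat torsion-free connection. We write $\dev:\widetilde M\to\R^m$ for its developing map and denote covariant derivatives by a comma. A function $f$ on $M$ is called \emph{polynomial} if it is given by a polynomial in every affine chart. Equivalently, for some $\ell$ it solves the equation
\begin{align}
f_{,i_1\dots i_\ell}=0.\label{eq:poly}
\end{align}
The lift of $f$ to $\widetilde M$ is then the composition of $\dev$ with a polynomial on $\R^m$ which is invariant under the affine holonomy group.

Can a closed affine manifold carry a non-constant polynomial function? This question opens the paper \cite{GH82} of Goldman and Hirsch, and it is also the subject of Fried's paper \cite{Fried}. Both papers exclude such functions for special classes of manifolds; see also \cite{FGH}. Fried proved that the developing image of a closed affine manifold never lies between two parallel hyperplanes, and that for $m\le3$ every non-constant polynomial is unbounded on it. Later Goldman and Hirsch \cite{GH86} showed that the algebraic hull of the holonomy group is transitive on $\R^m$ if the closed manifold $M$ is complete or has a parallel volume form, so that there are no non-constant invariant polynomials in these cases. As far as we know, the general question has remained open. We answer it:

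\begin{thm}\label{thm:main}
There exists a closed, connected affine manifold $M$ with a non-constant polynomial function. It can be chosen diffeomorphic to $(\Gamma\backslash\widehat G)\times S^1\times S^1$, where $\Gamma$ is a cocompact lattice in a simply connected solvable Lie group $\widehat G$. In particular, $M$ is aspherical and its fundamental group is polycyclic.
\end{thm}

A continuous function on $M$ is bounded. Hence Fried's theorem for $m\leq 3$ does not extend to all dimensions:

\begin{cor}
There is a closed affine manifold on whose developing image a non-constant polynomial is bounded.
\end{cor}

\begin{rem}
Products with flat tori give examples in every sufficiently large dimension, and powers of $M$ carry any prescribed number of algebraically independent polynomial functions. The dimension produced by our proof is very large. We do not determine the smallest possible one.
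\end{rem}

\subsection{The pseudo-Riemannian analogue: Tanno equation with $c=0$}
For a Levi-Civita connection and $\ell=3$, equation \eqref{eq:poly} is the case $c=0$ of the Gallot-Tanno equation and of its K\"ahlerian version. Matveev and Mounoud \cite[Section 2]{MM} and Fedorova and Rosemann \cite[Theorem 2]{FR} showed that on a closed manifold of any signature it has only constant solutions: the Hessian is parallel and has opposite signs at a maximum and at a minimum. This argument does not use the metric, so the function in Theorem \ref{thm:main} has degree at least three. For a complete connection on a closed manifold, all solutions of \eqref{eq:poly} are constant for every $\ell$, since they are bounded polynomials along geodesics. Without completeness, the result for $\ell=3$ does not extend to all orders:

\begin{thm}\label{thm:metric}
There exists a closed, connected pseudo-Riemannian manifold on which equation \eqref{eq:poly}, taken with respect to the Levi-Civita connection, has a non-constant solution for some $\ell$.
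\end{thm}

Two steps of our construction resemble those by which the Tanno equation with $c\ne0$ is treated in \cite{FR}. There, a function is first replaced by an extended object containing its value and its derivatives, which turns non-linear operations on solutions into linear algebra. Then a polynomial in this object is chosen which is a projector. Its corner entry $\mu$ satisfies $\mu^2-\mu=-f_jf^j$, and so $\mu$ takes exactly the values $0$ and $1$ on its critical set. In \cite{FR} these steps prove rigidity, whereas ours prove existence. Adjoining derivatives turns a polynomial group action into an affine one (Lemma \ref{lem:extended}). An identity of the form $\mu^2-\mu=u^2\nu$ lets a single polynomial map reach both ends of an annulus (Lemma \ref{lem:projector}).

Other ingredients have the following precedents. Incomplete closed affine manifolds with complicated developing maps were constructed by Goldman \cite{Goldman} and by Sullivan and Thurston \cite{ST}. Winkelmann \cite{Winkelmann} found triangular and affine unipotent actions with unexpected quotients, and Doran and Giansiracusa \cite{DG} represented blow-ups of projective space as quotients of open subsets of affine space by solvable groups. The substitutions in Sections \ref{sec:annulus} and \ref{sec:torus} are affine modifications in the sense of \cite{KZ}. The lattice comes from the classical restriction of scalars, and the metric in Theorem \ref{thm:metric} is a variant of the Riemann extension of Patterson and Walker \cite{PW}.

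\subsection{Organisation of the paper}
In Section \ref{sec:reduction} we reduce Theorem \ref{thm:main} to finding a triangular polynomial action of a solvable group, together with a closed surface transverse to the orbits on which some invariant polynomial is non-constant. In Section \ref{sec:annulus} we write down an action on $\R^8$ with an invariant polynomial $F$ and a transverse annulus whose boundary lies in $\{F=0\}$. In Section \ref{sec:torus} we pass to an action on $\R^{28}$ for which four copies of this annulus fit together to a transverse torus, while $F$ remains a polynomial. Both theorems are deduced in Section \ref{sec:proof}.

\section{Closed transversals of triangular systems give closed affine manifolds}
\label{sec:reduction}

A \emph{triangular system} on $\R^n$, with ordered coordinates $x_1,\dots,x_n$, consists of the following data:
\begin{enumerate}
\item an action of $T=(\R_{>0})^d$ in which $\lambda\in T$ multiplies each coordinate by a Laurent monomial in $\lambda$, called the \emph{weight} of this coordinate;
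\item commuting vector fields $\xi_1,\dots,\xi_k$, where $k=n-d-2$, such that $T$ multiplies each $\xi_a$ by a Laurent monomial and
$$\xi_a(x_i)\in\Q[x_1,\dots,x_{i-1}]\quad\mbox{for all }a,i;$$
\item a $T$-invariant polynomial $F\in\Q[x_1,\dots,x_n]$ with $\xi_aF=0$ for all $a$.
\end{enumerate}
Let $\eta_1,\dots,\eta_d$ be the generators of the action of $T$ and consider the $2$-form
\begin{align}
\omega=\iota_{\eta_1}\cdots\iota_{\eta_d}\,\iota_{\xi_1}\cdots\iota_{\xi_k}\,(dx_1\wedge\dots\wedge dx_n).\label{eq:omega}
\end{align}
A \emph{transversal} is a smooth map $j:\Sigma\to\R^n$ from a surface, possibly with boundary, such that $j^*\omega$ has no zeros. This means that the $\eta$'s, the $\xi$'s and the image of $dj$ span $\R^n$ at every point of $\Sigma$. A transversal need not be injective and may meet an orbit many times. This section is devoted to

\begin{thm}\label{thm:reduction}
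Suppose a triangular system has a transversal $j:\Sigma\to\R^n$ with $\Sigma$ closed and connected. Then there are a simply connected solvable Lie group $\widehat G$, a cocompact lattice $\Gamma\subset\widehat G$ and an affine structure on $(\Gamma\backslash\widehat G)\times\Sigma$ for which the function $F\circ j$ is polynomial.
\end{thm}

\begin{con}
The groups $T\ltimes U$ below are the identity components of the real points of algebraic groups over $\Q$, each a semidirect product of a split torus and a unipotent group. An action is called \emph{rational} if it comes from an algebraic action of this algebraic group which is defined over $\Q$.
\end{con}

\subsection{The extended system is affine}
The fields $\xi_a$ are commuting locally nilpotent derivations of $\Q[x_1,\dots,x_n]$. Together with $T$, their flows therefore define a rational action of a group $G_0=T\ltimes\R^k$. This action preserves $F$ and has the form
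\begin{align}
(gx)_i=\chi_i(g)\,x_i+c_i(g;x_1,\dots,x_{i-1}),\label{eq:triangular}
\end{align}
where $\chi_i$ is a character and $c_i(g;\cdot)$ is a polynomial of degree bounded independently of $g$. To remove the non-linear terms, we replace each coordinate in turn by a whole Taylor polynomial, of which this coordinate is the value. We then enlarge the group so that it moves the adjoined derivatives freely.

\begin{lem}\label{lem:extended}
There are a group $G=T\ltimes U=G_0\ltimes H$ with $U=\R^k\ltimes H$ unipotent, and rational actions of $G$ by affine transformations on two vector spaces $\cA$ and $\cB$, with the following properties.
\begin{enumerate}
\item There is a $G$-equivariant polynomial map $\pi:\cA\to\R^n$, where $G$ acts on $\R^n$ through $G/H=G_0$.
\item The map $\pi$ has a smooth section $\sigma$ such that $H\times\R^n\to\cA$, $(h,x)\mapsto h\sigma(x)$, is a diffeomorphism.
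\item The group $T$ fixes $0\in\cB$, and $U$ acts simply transitively on $\cB$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{eq:triangular}, the group $G_0$ acts on the space $\R^i$ of the first $i$ coordinates. By induction on $i$ we construct $G_i=G_0\ltimes H_i$, $\cA_i$, $\cB_i$, $\pi_i$, $\sigma_i$ having the stated properties with $\R^i$ in place of $\R^n$. For $i=0$ we take $H_0=\{1\}$, $\cA_0=\{0\}$ and $\cB_0=\R^k$. On $\cB_0$ the group $\R^k$ acts by translations and $T$ by conjugation.

Suppose step $i$ is done. For $g\in G_i$ write $\chi(g)=\chi_{i+1}(g)$ and $c_g=c_{i+1}(g;\pi_i(\cdot))$, both computed from the image of $g$ in $G_0$. The $c_g$ are polynomials on $\cA_i$ whose degrees are bounded by some $\delta\geq0$. Let $\cP$ be the space of all polynomials of degree at most $\delta$ on $\cA_i$. Since $\pi_i$ is equivariant, the formula
$$g(a,x_{i+1})=(ga,\ \chi(g)x_{i+1}+c_g(a))$$
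defines an action of $G_i$ on $\cA_i\times\R$. The element $g$ takes the graph of $p\in\cP$ to the graph of
$$gp:=(\chi(g)\,p+c_g)\circ g^{-1}.$$
This polynomial lies in $\cP$ because $g$ is affine on $\cA_i$. We obtain an affine action of $G_i$ on $\cA_{i+1}:=\cA_i\times\cP$, for which the map
$$\pi_{i+1}(a,p):=(\pi_i(a),\,p(a))$$
is equivariant.

Let $\cN$ be the quotient of $\cP$ by the constants. For $a\in\cA_i$ consider the Euler operator centred at $a$,
$$E_a:\cN\to\cP,\qquad (E_aq)(X)=dq_X(X-a).$$
It multiplies the part of $q$ which is homogeneous of degree $s$ in $X-a$ by $s$. Hence it is an isomorphism of $\cN$ onto $\{p\in\cP:p(a)=0\}$. Moreover, $E_aq$ depends affinely on $a$. Thus
$$q\cdot(a,p)=(a,\ p+E_aq)$$
is an affine action of the vector group $\cN$ on $\cA_{i+1}$, and it preserves $\pi_{i+1}$. For an affine map $g$ we have $(E_aq)\circ g^{-1}=E_{ga}(q\circ g^{-1})$. Consequently, conjugation by $g\in G_i$ acts on $\cN$ by the linear map $q\mapsto\chi(g)\,q\circ g^{-1}$. This gives an affine action of $G_{i+1}:=G_i\ltimes\cN$ on $\cA_{i+1}$, and we put $H_{i+1}:=H_i\ltimes\cN$. Property (1) holds.

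Let $\sigma_{i+1}(x,x_{i+1})=(\sigma_i(x),x_{i+1})$, where the second entry is a constant polynomial. The group $H_i$ fixes the constant polynomials. Hence for $q\in\cN$ and $h\in H_i$,
$$qh\,\sigma_{i+1}(x,x_{i+1})=(a,\ x_{i+1}+E_aq),\qquad\mbox{where }a=h\sigma_i(x).$$
From the right-hand side one recovers $h$, $x$, $x_{i+1}$ and $q$ uniquely and smoothly, and every point of $\cA_{i+1}$ occurs. This proves (2).

Finally, put $\cB_{i+1}=\cB_i\times\cN$. We let $G_i$ act on the second factor by the linear maps above, and we let $\cN$ act by translations of this factor. Then (3) is inherited from $\cB_i$. All formulas are algebraic and defined over $\Q$, and an extension of a unipotent group by a vector group is unipotent. This completes the induction.
\end{proof}

\subsection{After doubling the unipotent part, there is a cocompact lattice}
Let $\widehat G=T\ltimes(U\times U)$, where $\lambda\in T$ acts on the first factor as conjugation by $\lambda$ and on the second as conjugation by $\lambda^{-1}$. This is a solvable Lie group diffeomorphic to a Euclidean space. We let it act affinely on $\cA\times\cB$ by
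\begin{align}
(u,u')\lambda\cdot(a,b)=(u\lambda\,a,\ u'\lambda^{-1}b).\label{eq:action}
\end{align}
Put $\cO=\Z[\sqrt2]$ and denote the conjugation $\sqrt2\mapsto-\sqrt2$ by a bar.

\begin{lem}\label{lem:lattice}
The group $\widehat G$ has a polycyclic cocompact lattice $\Gamma$. In a suitable basis of $\cA\times\cB$, the linear parts of all elements of $\Gamma$ have entries in $\cO$.
\end{lem}

\begin{proof}
Choose a faithful representation over $\Q$ of the algebraic group underlying $G$ which contains the linear parts of the actions on $\cA$ and on $\cB$ as direct summands. In each summand choose a rational basis in which $T$ is diagonal. Let $\Lambda\subset U$ consist of the elements whose matrices are invertible over $\cO$.

The integer points of a unipotent matrix group defined over $\Q$ form a cocompact lattice in its group of real points, see \cite{BHC} or \cite[Chapter II]{Raghunathan}. We apply this to the restriction of scalars of $U$ from $\Q(\sqrt2)$ to $\Q$. It follows that $\widehat\Lambda=\{(u,\bar u):u\in\Lambda\}$ is a cocompact lattice in $U\times U$.

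Let $\Delta\subset T$ be the cocompact lattice of elements whose components are integer powers of $3+2\sqrt2$. The matrix of $\lambda\in\Delta$ is invertible over $\cO$ and satisfies $\bar\lambda=\lambda^{-1}$. So $\lambda$ normalises $\Lambda$, and $\overline{\lambda u\lambda^{-1}}=\lambda^{-1}\bar u\lambda$. Therefore $\Delta$ normalises $\widehat\Lambda$ in $\widehat G$, and $\Gamma=\Delta\ltimes\widehat\Lambda$ has the required properties.
\end{proof}

\subsection{The developing map}
\begin{proof}[Proof of Theorem \ref{thm:reduction}]
Since $j$ is a transversal, the map $G_0\times\Sigma\to\R^n$, $(g,p)\mapsto g\,j(p)$, is a local diffeomorphism along $\{1\}\times\Sigma$. By equivariance it is one everywhere. It is covered by the map
$$G\times\Sigma\to\cA,\qquad(g,p)\mapsto g\,\sigma(j(p)).$$
By Lemma \ref{lem:extended}(2) this is a morphism of principal $H$-bundles, so it is a local diffeomorphism too. Using Lemma \ref{lem:extended}(3) we conclude that
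\begin{align}
\dev:\widehat G\times\Sigma\to\cA\times\cB,\qquad
\dev\big((u,u')\lambda,\,p\big)=(u,u')\lambda\cdot\big(\sigma(j(p)),0\big)=\big(u\lambda\,\sigma(j(p)),\ u'\cdot 0\big)\label{eq:dev}
\end{align}
is a local diffeomorphism. It intertwines left multiplication in $\widehat G$ with the affine action \eqref{eq:action}. The pull-back of the flat connection is therefore left-invariant and descends to the closed manifold $(\Gamma\backslash\widehat G)\times\Sigma$. Its affine charts are induced by $\dev$. The polynomial $(a,b)\mapsto F(\pi(a))$ on $\cA\times\cB$ is $\widehat G$-invariant, so its composition with $\dev$ equals $F(\pi(\sigma(j(p))))=F(j(p))$.
\end{proof}

\section{There exists a triangular system with a transversal annulus}
\label{sec:annulus}

We first construct an immersed strip in the plane. The annulus will be mapped onto this strip by two invariant functions, with folds along the two long sides.

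\subsection{Two polynomial curves bound an immersed strip}
Consider the polynomials
$$P(r)=r^3-r,\qquad b(r)=r-\tfrac78r^3+\tfrac78r^{15},\qquad Q=P\circ b,\qquad D=Q-P.$$
Note that $b(\pm1)=\pm1$ and $P(\pm1)=Q(\pm1)=0$.

\begin{lem}\label{lem:signs}
If $r\in[-1,1]$ and $D(r)=0$, then $Q'(r)P'(r)>0$.
\end{lem}

\begin{proof}
We have $D=(b-r)(b^2+br+r^2-1)$ and $Q'(r)P'(r)=P'(b)\,b'(r)\,P'(r)$. The first factor of $D$ vanishes only at $r=0,\pm1$. At these points $P'(b)=P'(r)\neq0$, while $b'(0)=1$ and $b'(\pm1)=\frac{23}2$.

For the second factor put $s=r^2$, $c_0=1-\frac78s$ and $c=c_0+\frac78s^7$, so that $b=cr$ and $0<c_0\le c\le1$. The second factor is $q=s(c^2+c+1)-1$. We compare it with
$$q_0=s(c_0^2+c_0+1)-1=\tfrac17(1-8c_0^3).$$
The function $q_0$ is strictly increasing in $s$. It equals $-\frac{31}{512}$ at $s=\frac12$ and $0$ at $s=\frac47$. Since $0\le q-q_0\le3s^8$, every zero of $q$ satisfies $\frac12<s\le\frac47$. Using $(\frac47)^7<\frac1{50}$, we find at such a zero
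$$b'=1-\tfrac{21}8s+\tfrac{105}8s^7<1-\tfrac{21}{16}+\tfrac{105}{400}<0.$$
Moreover, $b^2+br+r^2=1$ and $0<c<1$ give $3b^2<1<3r^2$, that is, $P'(b)<0<P'(r)$. The product of the three factors is positive.
\end{proof}

For a positive integer $C$ define
$$R_1(r)=C\int_0^rD,\qquad R_2=R_1+P',$$
$$\Phi(r,\rho)=(1-\rho)Q(r)+\rho P(r),\qquad\Psi(r,\rho)=(1-\rho)R_1(r)+\rho R_2(r).$$

\begin{cor}\label{cor:strip}
If $C$ is large enough, the Jacobian $J=\Phi_r\Psi_\rho-\Phi_\rho\Psi_r$ is positive on $[-1,1]\times[0,1]$.
\end{cor}

\begin{proof}
We have $J=J_0+CD^2$, where $J_0=(1-\rho)Q'P'+\rho(P')^2+\rho P''D$ does not depend on $C$. By Lemma \ref{lem:signs}, $J_0>0$ wherever $D=0$. Hence $D^2$ has a positive lower bound on the compact set $\{J_0\le0\}$.
\end{proof}

We fix such a $C$ from now on.

\subsection{The system on $\R^8$}\label{sec:eight}
Let $T=(\R_{>0})^3$ act on $\R^8$ with the following ordered coordinates and weights:
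$$
\begin{array}{c|cccccccc}
x&u_1&u_2&m_1&m_2&h&z&y&t\\ \hline
\mbox{weight}\vphantom{\Big|}&\lambda_1&\lambda_2&\lambda_1^{-2}\lambda_3&\lambda_2^{-2}\lambda_3&1&\lambda_1^{-2}&(\lambda_1\lambda_2)^{-2}&(\lambda_1\lambda_2)^{-2}\lambda_3
\end{array}
$$
Put $u=u_1u_2$ and
\begin{gather}\label{eq:functions}
\begin{gathered}
l=u_1^2m_1,\qquad A=u_1^2m_1+u_2^2m_2,\qquad\tilde h=b(h)+u_1^2z,\\
F=P(\tilde h)+u^2y,\qquad B=(A-l)R_1(h)+l\,R_2(\tilde h)+u^2t.
\end{gathered}
\end{gather}
The functions $\tilde h$ and $F$ are $T$-invariant, and $l,A,B$ have weight $\lambda_3$. On the set $\{u\ne0\}$ the functions $(u_1,u_2,l,A,h,\tilde h,F,B)$ form a second coordinate system. In this system we define
$$\xi_1=u_1^2\,\partial_h,\qquad\xi_2=u^2\,\partial_{\tilde h},\qquad\xi_3=u^2\,\partial_l.$$
These fields commute, annihilate $F$ and are multiplied by monomials under $T$. Solving \eqref{eq:functions} for $m_1,m_2,z,y,t$, we find their expressions in the original coordinates:
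\begin{align*}
\xi_1&=u_1^2\,\partial_h-b'(h)\,\partial_z-m_2R_1'(h)\,\partial_t,\\
\xi_2&=u_2^2\,\partial_z-P'(\tilde h)\,\partial_y-u_1^2m_1R_2'(\tilde h)\,\partial_t,\\
\xi_3&=u_2^2\,\partial_{m_1}-u_1^2\,\partial_{m_2}+\big(R_1(h)-R_2(\tilde h)\big)\,\partial_t.
\end{align*}
So they extend to $\R^8$, and together with $T$ and $F$ they form a triangular system.

\begin{lem}\label{lem:annulus}
This system has a transversal $j_0:[-1,1]\times(\R/2\pi\Z)\to\R^8$ on which $F$ is non-constant. The map $j_0(r,\theta)$ is polynomial in $r,\cos\theta,\sin\theta$, and
\begin{align}
j_0(\pm1,\theta)=(\sin2\theta,\ \cos2\theta,\ 1,\ 1,\ \pm1,\ 0,\ 0,\ 0).\label{eq:boundary}
\end{align}
\end{lem}

\begin{proof}
The change of coordinates \eqref{eq:functions} is triangular with Jacobian $u_1^2u^6$. The standard volume form is therefore
$$u_1^{-2}u^{-6}\ du_1\wedge du_2\wedge dl\wedge dA\wedge dh\wedge d\tilde h\wedge dF\wedge dB.$$
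Contraction with $\xi_1,\xi_2,\xi_3$ gives $\pm u^{-2}du_1\wedge du_2\wedge dA\wedge dF\wedge dB$. In the second coordinate system the generators of $T$ are $u_1\partial_{u_1}$, $u_2\partial_{u_2}$ and $l\partial_l+A\partial_A+B\partial_B$. Hence
\begin{align}
\omega=\pm\,u^{-1}\,dF\wedge(A\,dB-B\,dA)\qquad\mbox{on }\{u\neq0\}.\label{eq:omega8}
\end{align}
Write $\rho=\sin^22\theta$ and define the first six components of $j_0$ by
$$u_1=\sin2\theta,\quad u_2=\cos2\theta,\quad m_1=m_2=1,\quad h=r,\quad z=r-b(r).$$
Then $l=\rho$, $A=1$, $u^2=\rho(1-\rho)$ and $\tilde h=(1-\rho)b(r)+\rho r$. The remaining components are
$$y=\frac{\Phi(r,\rho)-P(\tilde h)}{\rho(1-\rho)},\qquad t=\frac{R_2(r)-R_2(\tilde h)}{1-\rho}.$$
Since $\tilde h=b(r)$ for $\rho=0$ and $\tilde h=r$ for $\rho=1$, both quotients are polynomials in $r$ and $\rho$. For $r=\pm1$ we have $\tilde h=r$ and $\Phi=0$, which gives \eqref{eq:boundary}.

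By construction $F\circ j_0=\Phi(r,\rho)$, which is non-constant, and $B\circ j_0=\Psi(r,\rho)$. Since $d\rho=4u\,d\theta$, formula \eqref{eq:omega8} yields
\begin{align}
j_0^*\omega=\pm4\,J(r,\sin^22\theta)\ dr\wedge d\theta\label{eq:pullback}
\end{align}
with a fixed sign. This holds where $u\ne0$, and by continuity everywhere. By Corollary \ref{cor:strip} the form has no zeros.
\end{proof}

\subsection{A projector joins the two boundary circles inside $\{F=0\}$}
The circles \eqref{eq:boundary} lie over two different roots $h=\pm1$ of $Q$. To reach both with one polynomial map into $\{F=0\}$, we set $h=2\mu-1$, where $\mu$ is a non-trivial projector modulo $u^2$.

Consider $\R^7$ with coordinates $e=(v_1,v_2,n_1,n_2,a_1,a_2,a_3)$. Let $T$ act so that $v_i$ has the weight of $u_i$, $n_i$ has the weight of $m_i$, and each $a_i$ has weight $(\lambda_1\lambda_2)^{-2}$. Define two loops in $\R^7$ by
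\begin{align*}
c_+(\theta)&=(\sin2\theta,\ \cos2\theta,\ 1,\ 1,\ 0,\ 0,\ 0),\\
c_-(\theta)&=(1,\ 1,\ 1,\ 1,\ 1-\sin2\theta,\ 1-\cos2\theta,\ 1).
\end{align*}

\begin{lem}\label{lem:projector}
There is a $T$-equivariant polynomial map $\psi:\R^7\to\R^8$ with rational coefficients such that $F\circ\psi=0$ and $\psi(c_\pm(\theta))=j_0(\pm1,\theta)$.
\end{lem}

\begin{proof}
The polynomials
$$\kappa_i=1-v_1^2v_2^2a_i\quad(i=1,2,3),\qquad\mu=\kappa_1^2\kappa_2^2\kappa_3$$
are $T$-invariant. Since $v_1^2v_2^2$ divides $\mu-1$, the quotient $\nu=\kappa_3(\mu-1)/(v_1v_2)^2$ is a polynomial of weight $(\lambda_1\lambda_2)^{-2}$. Write $Q(h)=(h^2-1)Q_0(h)$ and define $\psi$ by
$$u_i=\kappa_iv_i,\qquad m_i=n_i,\qquad h=2\mu-1,\qquad z=0,\qquad y=-4\nu\,Q_0(2\mu-1),\qquad t=0.$$
This map is equivariant, and along it we have
$$\mu^2-\mu=u^2\nu.$$
Hence $h^2-1=4u^2\nu$ and $F\circ\psi=Q(h)+u^2y=0$.

On the subspace $a_1=a_2=a_3=0$, which contains $c_+$, we have $\kappa_i=\mu=1$ and $\nu=0$. On $c_-$ we have $\kappa_1=\sin2\theta$, $\kappa_2=\cos2\theta$ and $\kappa_3=\mu=\nu=0$. In both cases we obtain \eqref{eq:boundary}.
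\end{proof}

\section{The annulus can be closed up to a torus}
\label{sec:torus}

We now combine Lemmas \ref{lem:annulus} and \ref{lem:projector} to obtain

\begin{thm}\label{thm:torus}
There is a triangular system on $\R^{28}$ with a transversal $j:S^1\times S^1\to\R^{28}$ on which the invariant polynomial of the system is non-constant.
\end{thm}

Throughout this section $T$, $\xi_a$, $\eta_a$, $F$ and $\omega$ refer to the system of Section \ref{sec:eight}.

\subsection{Two coordinate systems on $\R^{28}$}
We can write $c_\pm(\theta)=\hat c_\pm(\cos\theta,\sin\theta)$, where $\hat c_\pm:\R^2\to\R^7$ are homogeneous quadratic maps with integer coefficients. For $s=(s_1,\dots,s_5)$ put
$$\phi_\pm(s)=(s_1s_2)^2\,\Big(s_4^2+s_5^2,\ \ (s_1,s_2,s_3)\cdot\hat c_\pm(s_4,s_5)\Big)\in\R\times\R^7.$$
The dot means that each coordinate of $\R^7$ is multiplied by its weight, evaluated at $\lambda=(s_1,s_2,s_3)$. The factor $(s_1s_2)^2$ clears all denominators, so the maps $\phi_\pm$ are polynomial. They are homogeneous of degree two in $(s_4,s_5)$, and
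\begin{align}
\phi_\pm(1,1,1,\cos\theta,\sin\theta)=(1,c_\pm(\theta)).\label{eq:phi}
\end{align}
On $\R^{28}$ we take, in this order, the coordinates
\begin{align}
\eps_+,\eps_-\in\R,\qquad s^+,s^-\in\R^5,\qquad w'\in\R,\qquad\tau'\in\R^7,\qquad x'\in\R^8,\label{eq:first}
\end{align}
where $x'$ is ordered as in Section \ref{sec:eight}. Put $\eps=\eps_+\eps_-$, fix an integer $K\ge\deg F\cdot\deg\psi$, and define
\begin{gather}\label{eq:change}
\begin{gathered}
(w,\tau)=\eps_-^2\,\phi_+(s^+)+\eps_+^2\,\phi_-(s^-)+\eps^2\,(w',\tau'),\\
e=\tau/w,\qquad x=\psi(e)+\eps^2w^Kx'.
\end{gathered}
\end{gather}
On the dense open set $\{\eps w\neq0\}$, the functions
\begin{align}
\eps_+,\ \eps_-,\ s^+,\ s^-,\ w,\ e,\ x\label{eq:second}
\end{align}
form a second coordinate system. The map $x$ has poles along $\{w=0\}$, but they cancel in $F$:

\begin{lem}\label{lem:polynomial}
The function $\widehat F=F(x)$ is a polynomial with rational coefficients in the coordinates \eqref{eq:first}.
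\end{lem}

\begin{proof}
Since $F\circ\psi=0$, Taylor's formula gives
$$\widehat F=\sum_{|I|\ge1}\frac1{I!}\,(\partial^IF)\big(\psi(\tau/w)\big)\,(\eps^2w^Kx')^I,$$
where $I$ runs over multi-indices. Every term contains a factor $w^K$, which clears its denominator.
\end{proof}

\subsection{The new system is triangular}
Let $(\lambda,\alpha,\beta_+,\beta_-)\in\widehat T=T\times(\R_{>0})^3$ act in the coordinates \eqref{eq:second} by
\begin{gather*}
\eps_\pm\mapsto\beta_\pm\eps_\pm,\qquad s^\pm_i\mapsto\lambda_is^\pm_i\quad(i=1,2,3),\qquad s^\pm_i\mapsto\alpha\beta_\mp^{-1}s^\pm_i\quad(i=4,5),\\
w\mapsto(\alpha\lambda_1\lambda_2)^2w,\qquad e\mapsto\lambda\cdot e,\qquad x\mapsto\lambda\cdot x.
\end{gather*}
In the same coordinates consider the $10+7+3$ vector fields
\begin{align}
\eps_\pm^2\,\partial_{s_i^\pm},\qquad\eps^2w^L\,\partial_{e_i},\qquad\eps^2w^L\,\xi_a,\label{eq:fields}
\end{align}
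where $L$ is an integer and $\xi_a$ acts on the variables $x$.

\begin{lem}\label{lem:system}
If $L$ is large enough, the action of $\widehat T$ and the fields \eqref{eq:fields} extend to $\R^{28}$. Together with $\widehat F$ they form a triangular system with respect to the coordinates \eqref{eq:first}.
\end{lem}

\begin{proof}
The vectors $(w,\tau)=(w,we)$, $\eps_-^2\phi_+(s^+)$ and $\eps_+^2\phi_-(s^-)$ transform under $\widehat T$ by the same diagonal matrix. So do $x$ and $\psi(e)$, since $\psi$ is equivariant. By \eqref{eq:change}, each of the coordinates \eqref{eq:first} is therefore multiplied by a Laurent monomial.

The fields $\partial_{s_i^\pm}$, $\partial_{e_i}$, $\xi_a$ commute and annihilate $\eps_\pm$, $w$ and $\widehat F$. Hence the fields \eqref{eq:fields} commute and annihilate $\widehat F$. They are multiplied by monomials under $\widehat T$, and $\widehat F$ is $\widehat T$-invariant. The dimensions agree, since $28=6+20+2$.

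It remains to apply the fields to the coordinates \eqref{eq:first}. By \eqref{eq:change}, the only values which can be non-zero are
$$
\begin{array}{lll}
\eps_\pm^2\,\partial_{s_i^\pm}:&\quad s_i^\pm\mapsto\eps_\pm^2,&\quad(w',\tau')\mapsto-(\partial_i\phi_\pm)(s^\pm),\\[4pt]
\eps^2w^L\,\partial_{e_i}:&\quad\tau_i'\mapsto w^{L+1},&\quad x'\mapsto-w^{L-K}(\partial_i\psi)(\tau/w),\\[4pt]
\eps^2w^L\,\xi_a:&&\quad x_i'\mapsto w^{L-K}\,\xi_a(x_i).
\end{array}
$$
Here $w$ is a polynomial in the coordinates preceding $\tau'$, and $\tau$ is a polynomial in the coordinates preceding $x'$. The expression $\xi_a(x_i)$ is a polynomial in $x_1,\dots,x_{i-1}$, hence in $\eps,w,w^{-1},\tau,x_1',\dots,x_{i-1}'$. For large $L$ all negative powers of $w$ disappear. Then each coordinate is mapped to a polynomial with rational coefficients in the preceding ones.
\end{proof}

We fix such an $L$ and denote by $\widehat\omega$ the form \eqref{eq:omega} of the new system.

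\begin{lem}\label{lem:form}
On $\{\eps w\ne0\}$ we have $\widehat\omega=\pm2\,\eps^{-1}w^{8-8K+10L}\ x^*\omega$, with a fixed sign.
\end{lem}

\begin{proof}
Write $ds^\pm$, $de$ and $dx$ for the standard volume forms in the respective groups of variables. The change of coordinates \eqref{eq:change} is block triangular. Passing from $(w',\tau')$ to $(w,e)$ contributes the factor $\eps^{-16}w^7$ to the volume form, and passing from $x'$ to $x$ contributes $\eps^{-16}w^{-8K}$. So the standard volume form of $\R^{28}$ equals
$$\eps^{-32}w^{7-8K}\ d\eps_+\wedge d\eps_-\wedge ds^+\wedge ds^-\wedge dw\wedge de\wedge dx.$$
The scalar factors in \eqref{eq:fields} have the product $\eps^{10}(\eps^2w^L)^{10}$. Contraction with these fields therefore gives
$$\pm\,\eps^{-2}w^{7-8K+10L}\ d\eps_+\wedge d\eps_-\wedge dw\wedge\iota_{\xi_1}\iota_{\xi_2}\iota_{\xi_3}dx.$$
This form is annihilated by $\partial_{s_i^\pm}$ and $\partial_{e_i}$. Modulo these fields, the generators of $\widehat T$ are $\eps_+\partial_{\eps_+}$, $\eps_-\partial_{\eps_-}$, $2w\partial_w$, and three fields which differ from $\eta_1,\eta_2,\eta_3$ by multiples of $w\partial_w$. Contracting with them proves the formula.
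\end{proof}

\subsection{The transversal torus}
\begin{proof}[Proof of Theorem \ref{thm:torus}]
For $(\varphi,\theta)\in(\R/2\pi\Z)^2$ put $r=\cos2\varphi$, and define the first twenty components of $j(\varphi,\theta)$ by
$$\eps_+=\sin\varphi,\qquad\eps_-=\cos\varphi,\qquad s^+=s^-=(1,1,1,\cos\theta,\sin\theta),\qquad w'=0,\qquad\tau'=0.$$
By \eqref{eq:phi} and \eqref{eq:change} we then have
$$w=1,\qquad e=\frac{1+r}2\,c_+(\theta)+\frac{1-r}2\,c_-(\theta),\qquad\eps^2=\frac{1-r^2}4.$$
The last eight components are
$$x'=\frac{4\,\big(j_0(r,\theta)-\psi(e)\big)}{1-r^2}.$$
The numerator is a polynomial in $r$ whose coefficients are smooth functions of $\theta$. By Lemma \ref{lem:projector} it vanishes at $r=\pm1$. Hence $j$ is a smooth map of the torus, and
$$x(j(\varphi,\theta))=j_0(\cos2\varphi,\theta).$$
Since $dr=-4\eps\,d\varphi$, Lemma \ref{lem:form} and formula \eqref{eq:pullback} give
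$$j^*\widehat\omega=\pm32\,J(\cos2\varphi,\sin^22\theta)\ d\varphi\wedge d\theta.$$
This holds where $\eps\ne0$, and by continuity on the whole torus. By Corollary \ref{cor:strip}, $j$ is a transversal. Finally,
\begin{align}
\widehat F(j(\varphi,\theta))=Q(\cos2\varphi)\cos^22\theta+P(\cos2\varphi)\sin^22\theta,\label{eq:f}
\end{align}
and this function is not constant.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:metric}}
\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Theorem \ref{thm:reduction} to the system and the transversal of Theorem \ref{thm:torus}. We obtain an affine structure on the closed, connected manifold $M=(\Gamma\backslash\widehat G)\times S^1\times S^1$ for which the non-constant function \eqref{eq:f} is polynomial. The universal cover $\widehat G\times\R^2$ is contractible, and $\pi_1(M)=\Gamma\times\Z^2$ is polycyclic by Lemma \ref{lem:lattice}.
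\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:metric}]
Write $M=\Gamma\backslash X$ with $X=\widehat G\times S^1\times S^1$, and let $f$ be the polynomial function just constructed. Let $y^1,\dots,y^m$ be the components of the map \eqref{eq:dev} in the basis from Lemma \ref{lem:lattice}. For $\gamma\in\Gamma$ denote by $\gamma^\vee\in\GL_m(\cO)$ the inverse transpose of its linear part. We let $\Gamma$ act on $X\times\R^m\times\R^m$ by
$$\gamma(x,p,q)=\big(\gamma x,\ \gamma^\vee p,\ \overline{\gamma^\vee}\,q\big).$$
The action on the last two factors preserves the lattice $\{(a,\bar a):a\in\cO^m\}$. Dividing by the translations in this lattice and by $\Gamma$, we obtain a torus bundle $M'$ over $M$. It is closed and connected.

Choose a Euclidean fibre metric on the vector bundle over $M$ defined by the representation $\gamma\mapsto\overline{\gamma^\vee}$. It lifts to a $\Gamma$-invariant family $\langle\cdot,\cdot\rangle_x$, $x\in X$, of scalar products on the last factor $\R^m$. Since $(y,p,q)$ are local coordinates, the formula
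$$g=2\sum_{i=1}^m dy^i\,dp_i+\langle dq,dq\rangle_x$$
defines a metric of signature $(2m,m)$. It is invariant under $\Gamma$ and under the translations, so it descends to $M'$.

Each form $dy^i$ is closed and is dual to the Killing field $\partial_{p_i}$. Hence it is parallel. The pull-back of $f$ to $M'$ is non-constant and is locally a polynomial in $y^1,\dots,y^m$. It therefore satisfies \eqref{eq:poly} as soon as $\ell$ exceeds the degree of this polynomial.
\end{proof}

\end{document}
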